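\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[textheight=22cm,textwidth=16.6cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HT}{\mathcal H^d|_T}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ds}{(-\Delta)^s}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Stable solutions to fractional gradient systems]{The critical dimension for stable solutions to fractional gradient systems is $10s$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stable solutions to $\Ds u=\nabla F(u)$, where $0<s\le1$, $u$ is vector valued, and the right-hand side lies in a proper convex cone. For $n<10s$ we prove an interior H\"older estimate that does not depend on $F$. No convexity, monotonicity, or cooperativity is assumed. For $s=1$ this extends to gradient systems the theorem of Cabr\'e, Figalli, Ros-Oton, and Serra, in the optimal range $n\le 9$.

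We also show that $10s$ is the true threshold: for every $s\in(0,1)$ and every $n\geq3$ with $n>10s$, there are unbounded stable solutions. Thus the half-Laplacian admits stable singularities in dimension $6$, and small powers of the Laplacian in dimension $3$, although scalar equations with nonnegative convex nonlinearities are regular there.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved that stable solutions to $-\Delta u=f(u)$, with $f\ge0$, satisfy a universal H\"older estimate when $n\le9$. This fails for $n\ge10$. For the fractional Laplacian, two different thresholds appear in the literature. The first one is $n<10s$. It was found by Ros-Oton and Serra \cite{RS} for a special class of nonlinearities, and it is the range in which Cabr\'e and Sanz-Perela \cite{CS} extended the radial derivative estimate of \cite{CFRS}. The second one is the condition of Ros-Oton \cite{RO},
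\begin{equation}\label{gamma}
\frac{\Gamma^2(\frac{n+2s}4)}{\Gamma^2(\frac{n-2s}4)}<\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac{n-2s}2)},
\end{equation}
which says that the solution $-2s\log|x|$ of the exponential equation is unstable. It allows $n=7$ for every $s$, and $n=8$ for $s=1/2$.

This suggests that $10s$ only reflects a loss in the proofs. We show here that it is an actual critical dimension, that of the gradient system
\begin{equation}\label{eq}
\Ds u=\nabla F(u)\quad\text{in }\Omega\subset\R^n,\qquad u=(u^1,\dots,u^m),\qquad 0<s\le1 .
\end{equation}
Write $[\psi]=\|(-\Delta)^{s/2}\psi\|_{L^2(\R^n)}$. A solution is \emph{stable} if
\begin{equation}\label{stab}
\int_\Omega D^2F(u)\psi\cdot\psi\le[\psi]^2\qquad\text{for all }\psi\in C^\infty_c(\Omega;\R^m).
\end{equation}
The role of the hypothesis $f\ge0$ is played by the cone condition
\begin{equation}\label{cone}
|\nabla F(u)|\le\kappa\,\partial_1F(u)\quad\text{in }\Omega,
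\end{equation}
for some constant $\kappa\ge1$. If $\partial_iF\ge0$ for all $i$, then \eqref{cone} holds with $\kappa=\sqrt m$ after a rotation of $\R^m$. Conversely, under \eqref{cone} all the nonlinearities become nonnegative in the unknowns $u^1$ and $u^1+u^j/\kappa$, $j\ge2$.

Our first main result is the following estimate. We set $\|u\|_{L^1_s}=\int_{\R^n}|u|(1+|x|)^{-n-2s}$ if $s<1$, and $\|u\|_{L^1_1}=\|u\|_{L^1(B_1)}$.

\begin{theorem}\label{T1}
Let $s\in(0,1]$, $1\le n<10s$, and $F\in C^{2,\gamma}_{\rm loc}(\R^m)$ for some $\gamma>0$. Let $u\in C^2(B_1)\cap L^1_s$ be a stable solution to \eqref{eq} in $B_1$ satisfying \eqref{cone}. Then
\begin{equation}\label{holder}
\|u\|_{C^\alpha(\overline B_{1/2})}\le C\|u\|_{L^1_s},
\end{equation}
where $\alpha\in(0,s)$ and $C$ depend only on $n$, $s$, $m$, and $\kappa$.
\end{theorem}

For $m=1$ and $s=1$ this is the interior H\"older estimate of \cite{CFRS}. For $m=1$ and $s=1/2$ it is that of \cite{CS}, now without convexity. Both proofs use the Sternberg--Zumbrun form of stability, which is not available for noncooperative systems.

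The second main result shows that $10s$ cannot be increased.

\begin{theorem}\label{T2}
Let $s\in(0,1)$, $n\ge3$, and $n>10s$. There exist $m$ and $\kappa$ with the following properties.
\begin{enumerate}
\item[(a)] For some $F\in C^\infty(\R^m)$ with $|\nabla F|\le\kappa\,\partial_1F$ in all of $\R^m$, system \eqref{eq} has a stable weak solution $u\in H^1_{\rm loc}(\R^n)\cap L^1_s$ in $\R^n$, smooth outside the origin, with $u^1=-\log|x|$ and $u^2,\dots,u^m$ bounded.
\item[(b)] For some $F\in C^\infty(\R^m)$, system \eqref{eq} has a smooth stable solution in $\R^n$ that satisfies \eqref{cone} and agrees with the solution in {\rm(a)} outside a ball. Consequently, \eqref{holder} fails even with $L^\infty$ in place of $C^\alpha$.
\end{enumerate}
\end{theorem}

In \cite{CS} the restriction $n<10s$ was attributed to the way in which the test function is extended to the half-space. By Theorem~\ref{T2}, it cannot be removed by any choice of test function or of extension, as long as the argument applies equally to systems satisfying \eqref{cone}.

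Scaling gives a Liouville theorem, which by Theorem~\ref{T2}(b) is false when $s<1$, $n\ge3$, and $n>10s$.

\begin{corollary}\label{C}
Let $n$, $s$, $F$, and $\alpha$ be as in Theorem~\ref{T1}. A stable $C^2$ solution in $\R^n$ satisfying \eqref{cone} and $|u(x)|\le C(1+|x|)^\beta$, for some $\beta<\alpha$, is constant.
\end{corollary}

\subsection{Known results and remaining cases}
For a scalar equation with $f$ nonnegative and \emph{convex}, Xiao \cite{X} has recently proved the H\"older estimate in the full range \eqref{gamma}. The test function there is a nonlocal correction of the radial derivative, and convexity gives a sign to the resulting error. Our theorems show that, unlike for the Laplacian, this threshold differs from the one for gradient systems. For sign-changing scalar nonlinearities and $s=1$, see \cite{HZZ}.

The regularity results for systems that we know of concern cooperative nonlinearities, and require radial symmetry, low dimensions, or a particular form of $F$. See Cowan and Fazly \cite{CF} and Costa, de Souza, and Montenegro \cite{CSM} for $s=1$, and Fazly \cite{F} for $s<1$.

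We do not decide the borderline case $n=10s<10$, nor the case $10s<n\le2$. Our examples have $m$ and $\kappa$ large, and we do not claim that they satisfy $\partial_iF\ge0$ in orthonormal coordinates. Whether \eqref{gamma} suffices for a single equation with nonconvex $f\geq0$ is not settled here.

\subsection{Outline of the proofs}
The proof of Theorem~\ref{T1} has three steps.

$\bullet$ \textbf{Step 1.} The test function of \cite{CFRS,CS} makes the scaled Dirichlet energy almost monotone, and the radial derivative square summable over scales. A blow-up reduces \eqref{holder} to a Liouville theorem with a small exponent $\alpha$.

$\bullet$ \textbf{Step 2.} If this Liouville theorem fails along $\alpha\to0$, then at suitable points and scales the energy concentrates on a plane of dimension $n-2s$. Hence $s=1/2$ or $s=1$. We borrow from harmonic map theory the defect measures of Lin \cite{L} and the choice of a best plane by second moments from Naber and Valtorta \cite{NV}. The exceptional role of $s=1/2$ is familiar from \cite{MPS}.

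$\bullet$ \textbf{Step 3.} In the two remaining cases we blow up again, at amplitude $\sqrt\alpha$. The cone condition forces the plane to carry a nonzero flux, and we show that such a plane is unstable.

For Theorem~\ref{T2} we choose the solution first and the functional afterwards, in the spirit of \cite{SY}. An equivariant embedding $u$ solves a gradient system. By penalizing the distance to its image, we reduce stability to variations of the form $X\cdot\nabla u$. For these, the second variation is a sum over the components of $u$. A spiral $|x|^{i\xi}\Phi(x/|x|)$ is coercive on radial fields when $n>10s$, and $x/|x|$ is coercive on tangential fields. Together they absorb a small logarithmic component.

\subsection{Plan of the article}
Section~\ref{S2} collects the basic estimates. Sections~\ref{S3} and~\ref{S4} contain Steps 2 and 3, and Section~\ref{S5} completes the proofs of Theorem~\ref{T1} and Corollary~\ref{C}. Section~\ref{S6}, which is independent of the others, proves Theorem~\ref{T2}.

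\section{Estimates for the radial derivative}\label{S2}

Set $d=n-2s$ and $a=1-2s$. In Sections~\ref{S2}--\ref{S4} we assume
\[
0<d<8s,
\]
and $c,C$ denote positive constants depending only on $n,s,m,\kappa$.

If $s<1$, we write $x=(x',y)\in\R^n\times[0,\infty)$ and let $v$ be the Caffarelli--Silvestre extension of $u$ \cite{CaSi}, so that $\dv(y^a\nabla v)=0$. For $z\in\R^n=\{y=0\}$, $\B_r(z)$ is the half-ball centered at $z$, including its flat part $B_r(z)$. If $s=1$ there is no variable $y$, the weight $y^a$ stands for $1$, $v=u$, and $\B_r(z)=B_r(z)$. In both cases $\B_r$ has weighted volume $cr^{d+2}$. Subscripts on $v$ denote derivatives. Put
\[
w_z=(x-z)\cdot\nabla v,\qquad
\Theta(z,r)=\frac1{r^{d}}\int_{\B_r(z)}y^a|\nabla v|^2,\qquad
W(z,r)=\frac1{r^{d+2}}\int_{\B_r(z)}y^a|w_z|^2 .
\]
For a compactly supported Lipschitz field $X$ tangent to $\{y=0\}$, let
\[
\delta E(X)=\int\Big\{|\nabla v|^2\dv(y^aX)-2y^a\sum_{i,j}\partial_iX^j\,v_i\cdot v_j\Big\}.
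\]

We call a continuous map $v\in H^1_{\rm loc}(\B_R,y^a)$, with trace $u$, \emph{admissible} if:
\begin{enumerate}
\item[(A1)] there is an $\R^m$-valued Radon measure $\mu$ on $B_R$, the \emph{flux}, such that $|\mu|\le\kappa\mu^1$ and $\int y^a\nabla v\cdot\nabla\varphi=\int\varphi\cdot d\mu$ for all continuous compactly supported $\varphi\in H^1(y^a)$;
\item[(A2)] $\delta E(X)=0$ whenever the restriction of $X$ to $\R^n$ is divergence free;
\item[(A3)] $s\,\delta E((x-z)\eta^2)\le\int y^a|w_z|^2|\nabla\eta|^2$ for all $z\in\R^n$ and all compactly supported Lipschitz $\eta$.
\end{enumerate}
It is \emph{entire} if $R=\infty$. The class does not involve $F$. It is preserved by dilations, rigid motions of $\R^n$, addition of constants, and multiplication by positive constants.

\begin{lemma}\label{adm}
If $u$ is as in Theorem~\ref{T1}, then $v$ is admissible in $\B_1$.
\end{lemma}

\begin{proof}
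This is the computation of \cite[Lemma 2.3]{CS}, summed over the components. For $s<1$ the integrations by parts are justified by \cite[Lemma A.3]{CS}, whose proof only needs the right-hand side to be $C^{1,\gamma}$.

Property (A1) holds with $\mu=c_s\nabla F(u)$, for a constant $c_s>0$. Multiplying the equation of $v$ by $X\cdot\nabla v$ gives
\begin{equation}\label{poh}
\delta E(X)=-2\int(X\cdot\nabla u)\cdot d\mu=2c_s\int_{\R^n}F(u)\dv_{\R^n}X ,
\end{equation}
and hence (A2). The map $w_z$ solves the same equation as $v$, with flux $c_sD^2F(u)w_z+2s\mu$. By \eqref{stab} and the trace inequality, $c_s\int_{\R^n}D^2F(u)\psi\cdot\psi\le\int y^a|\nabla\psi|^2$. Taking $\psi=w_z\eta$ we get
\[
-2s\int\eta^2w_z\cdot d\mu\le\int y^a|w_z|^2|\nabla\eta|^2 ,
\]
which is (A3) by \eqref{poh}.
\end{proof}

\begin{lemma}\label{basic}
Let $v$ be entire and admissible, and let $\bar v(z,r)$ be its weighted mean in $\B_r(z)$. Then
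\begin{gather}
\sup_{\rho\le r}\Theta(z,\rho)+\int_0^rW(z,\rho)\frac{d\rho}\rho\le C\Theta(z,r),\label{mono}\\
\mu^1(B_r(z))\le Cr^dW(z,2r)^{1/2},\qquad
|u(z)-\bar v(z,r)|\le C\int_0^rW(z,\rho)^{1/2}\frac{d\rho}\rho.\label{mean}
\end{gather}
Moreover, after subtracting a constant from $v$,
\begin{equation}\label{rep}
v=c\int_{B_{50}}|x-z|^{-d}d\mu(z)+v^0,\qquad |v^0|+|\nabla v^0|\le CW(0,100)^{1/2}\quad\text{in }\B_{30}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $z=0$ and $r=1$. We have
\[
\delta E(x\eta^2)=\int y^a\big\{(d\eta^2+x\cdot\nabla\eta^2)|\nabla v|^2-2w_0\cdot(\nabla\eta^2\cdot\nabla v)\big\}.
\]
Use (A3) with $\eta=\max\{|x|,\rho\}^{-d/2}\zeta$, where $\rho<1/2$ and $\zeta$ is a cut-off in $\B_1$ equal to $1$ in $\B_{1/2}$. This gives
\[
sd\,\Theta(0,\rho)+d\Big(2s-\frac d4\Big)\int_{\B_{1/2}\setminus\B_\rho}y^a|x|^{-d-2}|w_0|^2\le C\Theta(0,1).
\]
Now \eqref{mono} follows from Fubini's theorem and $W\le\Theta$. The first bound in \eqref{mean} is (A1) with a radial cut-off. The second holds because $\rho\,\partial_\rho\bar v(0,\rho)$ is the weighted mean of $w_0$ in $\B_\rho$.

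Since $c|x|^{-d}$ is the fundamental solution, $v^0$ has zero flux in $\B_{50}$. Such functions are smooth and satisfy interior estimates in terms of their $L^1(y^a)$ norm; see \cite{STV}. The potential in \eqref{rep} has $W^{1,1}(\B_{50},y^a)$ norm at most $CW(0,100)^{1/2}$, so the same bound holds for $x\cdot\nabla v^0$ in $L^1(y^a)$. This function also has zero flux and vanishes at the origin. Hence $|x\cdot\nabla v^0|\le CW(0,100)^{1/2}|x|$ in $\B_{40}$. Integrating along rays bounds $v^0-v^0(0)$, and then its gradient.
\end{proof}

\section{Concentration of the energy on a plane}\label{S3}

This section and the next one prove the following result.

\begin{proposition}\label{liou}
There is $\alpha\in(0,s)$, depending only on $n,s,m,\kappa$, such that every entire admissible map with $\sup_{z,r}r^{-2\alpha}\Theta(z,r)<\infty$ is constant.
\end{proposition}

Suppose that this is false. Then there are exponents $\alpha\to0$ and, after translating, dilating and multiplying by constants, entire admissible maps $v$ with $\Theta(z,r)\le r^{2\alpha}$ for all $z,r$ and $\Theta(0,1)\ge1/2$. We omit the index of the sequence and pass to subsequences freely.

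We say that a sequence is \emph{normalized} if $\alpha\to0$, \eqref{rep} holds, and
\begin{equation}\label{norm}
\Theta(z,r)\le Cr^{2\alpha}\ \text{ for all }z,r,\qquad\Theta(0,1)\ge c,\qquad W(0,100)\le C\alpha .
\end{equation}
Set $\sigma=\mu^1/\sqrt\alpha$. For a normalized sequence, Lemma~\ref{basic} gives
\begin{equation}\label{small}
\sigma(B_{50})\le C,\qquad\|v\|_{L^1(\B_{30},y^a)}\le C\sqrt\alpha,\qquad|u|\le\kappa u^1+C\sqrt\alpha\ \text{ in }B_{30}.
\end{equation}
For $r\le1$, split $(0,r)$ at the points $re^{-j/\alpha}$. The Cauchy--Schwarz inequality, \eqref{mono}, and \eqref{norm} yield
\begin{equation}\label{sup}
\sqrt\alpha\int_0^rW(z,\rho)^{1/2}\frac{d\rho}\rho\le C\sum_{j\ge0}\min\{\Theta(z,r),e^{-2j}\}^{1/2}\le C\Theta(z,r)^{1/4}.
\end{equation}
In particular $\sqrt\alpha|u|\le C$ in $B_{20}$ by \eqref{mean}, and so $|u||\mu|\le C\sigma$ there.

The sequence is bounded in $H^1(\B_{30},y^a)$ and tends to zero in $L^1(y^a)$, hence in $L^2_{\rm loc}(y^a)$. Testing (A1) we obtain, for each component and each cut-off $\zeta$ in $\B_{20}$,
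\begin{equation}\label{en}
\int y^a\zeta|\nabla v^i|^2=\int\zeta u^i\,d\mu^i+o(1).
\end{equation}
Let $\nu$, $\nu_{ij}$, and $\sigma_\infty$ be the weak limits in $\B_{20}$ of $y^a|\nabla v|^2$, $y^av_i\cdot v_j$, and $\sigma$. By \eqref{en} and the last bound in \eqref{small},
\begin{equation}\label{dom}
\nu\le C\sigma_\infty,\qquad\lim|u||\mu|\le\kappa^2\nu .
\end{equation}

We first find a place where the radial derivative is small for many centers at once.

\begin{lemma}\label{sel}
For every $\ep\in(0,1)$ there is a normalized sequence such that
\begin{equation}\label{good}
\liminf\Theta(0,\rho)\ge c\ \text{ for all }\rho>0,\qquad\int_{B_{10}}\big\{W(z,100)+W(z,100\ep)\big\}\,d\sigma(z)\le C\alpha .
\end{equation}
All the constants are independent of $\ep$.
\end{lemma}

\begin{proof}
For the initial sequence, \eqref{mono} gives $\int_1^{e^{1/\alpha}}W(0,100r)\,dr/r\le C$. So $W(0,100r)\le C\alpha$ for some $r\in[1,e^{1/\alpha}]$, and $\Theta(0,r)\ge c$ by \eqref{mono}. After dilating by $r$, the sequence is normalized.

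Let $b\in(0,1)$ and $G=\{z\in B_2:\Theta(z,e^{-b/\alpha})\ge b\}$. In \eqref{mean} with $r=1$, use \eqref{sup} for $\rho<e^{-b/\alpha}$ and the Cauchy--Schwarz inequality for the remaining $\rho$. We find $\sqrt\alpha|u|\le Cb^{1/4}+o(1)$ in $B_2\setminus G$. By \eqref{en},
\[
c\le C\int_{B_2}\sqrt\alpha|u|\,d\sigma+o(1)\le C\sigma(G)+Cb^{1/4}+o(1).
\]
Fix $b$ so small that $\sigma(G)\ge c$.

Let $g(z,r)=W(z,100r)+W(z,100\ep r)$ and $\bar g(z_0,r)=\fint_{B_{10r}(z_0)}g(z,r)\,d\sigma(z)$. Covering $B_\rho(z)$ by a bounded number of sets of diameter less than $\rho$ shows that $\int_{B_\rho(z)}\sigma(B_\rho(z_0))^{-1}d\sigma(z_0)\le C$. Therefore, by Fubini's theorem and \eqref{mono},
\[
\int_0^1\!\!\int_G(g+\bar g)\,d\sigma\,\frac{dr}r\le C\int_{B_{12}}\int_0^1g\,\frac{dr}r\,d\sigma\le C.
\]
Thus $g+\bar g\le C\alpha$ at some $z_0\in G$ and $r\in[e^{-b/(2\alpha)},1]$. The maps $v(z_0+r\,\cdot)$, minus suitable constants, have the required properties. The lower bound for $\Theta$ follows from $z_0\in G$ and \eqref{mono}.
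\end{proof}

\begin{lemma}\label{flat}
We must have $s=1/2$ or $s=1$. In these cases, write $x=(x'',x^\perp)\in\R^d\times\R^2$ and $T=\{x^\perp=0\}\subset\R^n$. After rotations of $\R^n$, the sequence of Lemma~\ref{sel} satisfies
\begin{equation}\label{tilt}
\int_{\B_{20}}|\nabla''v|^2+\int_{B_{10}}|z^\perp|^2d\sigma\le C\alpha ,
\end{equation}
and, for some constant $\vartheta\in[c,C]$ and every unit vector $e\in\R^n$ orthogonal to $T$,
\begin{equation}\label{plane}
\nu=\vartheta\,\HT,\qquad|e\cdot\nabla v|^2\rightharpoonup\nu/2\qquad\text{in }\B_8.
\end{equation}
\end{lemma}

\begin{proof}
The measure $\nu$ lives on $\R^n$, and
\begin{equation}\label{dens}
\nu(B_\rho(z))\le C\rho^d,\qquad\nu(\overline B_\rho)\ge c\rho^d\qquad(\rho\le1).
\end{equation}
If $s<1$, (A2) with $X=y\zeta e_y$ gives in the limit $(1+a)\nu=2\nu_{yy}$. Hence, for all $s\le1$,
\begin{equation}\label{hor}
\nu_{11}+\dots+\nu_{nn}=s\nu .
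\end{equation}
Rotate so that $\int_{B_{10}}z\otimes z\,d\sigma$ is diagonal, with entries $\lambda_1\ge\dots\ge\lambda_n$. Since $z\cdot\nabla v=w_0-w_z$, \eqref{norm} and \eqref{good} give
\begin{equation}\label{eig}
\sum_{i=1}^n\lambda_i\int_{\B_{20}}y^a|v_i|^2\le C\alpha .
\end{equation}
By \eqref{dens}, the $t$-neighborhood in $\overline B_1$ of a $j$-plane has $\nu$-measure at most $Ct^{d-j}$. As $\nu\le C\sigma_\infty$, it follows that
\begin{equation}\label{low}
\liminf\lambda_{j+1}\ge c\qquad\text{whenever }0\le j<d .
\end{equation}
If $s<1/2$ we can take $j=n-1$, and \eqref{eig} contradicts \eqref{hor}. So $s\ge1/2$ and $n\ge2$.

\emph{Case 1: $\liminf\lambda_{n-1}>0$.} By \eqref{low}, this always happens if $s<1$. Let $x''=(x_1,\dots,x_{n-1})$. By \eqref{eig} and \eqref{hor}, $\int y^a|\nabla''v|^2=O(\alpha)$ and $\nu_{nn}=s\nu$. Then $\lambda_n\le C\alpha$, so $\nu$ lives on $\{x_n=0\}$ in $B_{10}$. Let $\chi\in C_c^\infty(-1,1)$ satisfy $\chi(t)=t$ near $0$. For a smooth field $Y(x'')$ supported in $\{|x''|<8\}$, define
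\begin{equation}\label{XY1}
X_Y=\big(\chi'(x_n)\chi'(y)Y,\ -\chi(x_n)\chi'(y)\dv Y,\ -\chi'(x_n)\chi(y)\dv Y\big),
\end{equation}
where for $s=1$ we set $y=0$ and drop the last entry. Property (A2) applies to $X_Y$, and in the limit it reads
\[
0=\int\dv Y\,d\big(2\nu_{nn}+2\nu_{yy}-(2-2s)\nu\big)=2s\int\dv Y\,d\nu .
\]
Thus $\nu$ is a constant multiple of the measure of a hyperplane in $B_8$. By \eqref{dens}, $d=n-1$. So $s=1/2$, and the conclusions hold.

\emph{Case 2: $s=1$ and $\lambda_{n-1}\to0$.} Let $x''=(x_1,\dots,x_{n-2})$. Then $\nu$ lives on $T$ in $B_{10}$, and $\int|\nabla''v|^2\le C\alpha$ by \eqref{eig} and \eqref{low}. Every traceless linear field in $\R^2$ agrees near $0$ with a divergence free field $Z$ supported in the unit disk. Using $\zeta(x'')Z(x^\perp)$ in (A2), we see that the normal $2\times2$ block of $(\nu_{ij})$ is $\frac12\nu\,{\rm Id}$. Hence $\lambda_{n-1}\le C\alpha$ by \eqref{eig}. Finally, take a smooth $Z$ supported in the unit disk and equal to $x^\perp/2$ near $0$, and
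\begin{equation}\label{XY2}
X_Y=(Y\dv Z,\ -Z\dv Y).
\end{equation}
Then (A2) gives $\int\dv Y\,d\nu=0$, so $\nu$ has constant density on $T\cap B_8$.
\end{proof}

\section{Instability of a plane with nonzero flux}\label{S4}

Here $s=1/2$ or $s=1$, so there is no weight. The plane $T$ found above is unchanged by dilations in $x^\perp$, and the instability only appears at order $\alpha$ in the energy. The next lemma isolates that order.

\begin{lemma}\label{second}
There are entire admissible maps $V_k$, a vector $q\in\R^m\setminus\{0\}$, and a nonnegative symmetric $d\times d$ matrix $M$ such that, with $V=q\log|x^\perp|$,
\[
|x^\perp|\nabla V_k\to|x^\perp|\nabla V\ \text{ in }L^2_{\rm loc},\qquad\partial_iV_k\cdot\partial_jV_k\rightharpoonup M_{ij}\HT\ \text{ for }i,j\le d .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the flux is close to an $H^1$ graph.} Fix a small $\ep$ and take the sequence of Lemma~\ref{flat}. Consider the cubes $Q\subset T\cap B_4$ of a grid whose cubes have diameter $\ep$. Let $\widetilde Q=\{x:x''\in Q,\ |x^\perp|<\ep\}$ and $\widehat Q=\widetilde Q\cap\R^n$. By \eqref{dom} and \eqref{plane}, far enough along the sequence,
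\begin{equation}\label{boxes}
\sigma(\widehat Q)\ge c\ep^d,\qquad\int_{B_5\cap\{z''\in Q\}}|u|\,d|\mu|\le C\ep^d,\qquad\int_{\widetilde Q}|e\cdot\nabla v|^2\ge c\ep^d
\end{equation}
for all unit vectors $e\in\R^n$ orthogonal to $T$. Put
\[
g(z)=\frac{W(z,100\ep)+|z^\perp|^2}\alpha,\qquad t_Q=\frac1{\alpha\ep^d}\int_{\widetilde Q}|\nabla''v|^2 .
\]
Choose $z_Q\in\widehat Q$ with $g(z_Q)\le\fint_{\widehat Q}g\,d\sigma$. By \eqref{good} and \eqref{tilt}, $\int_{B_{10}}g\,d\sigma\le C$ and $\sum_Q\ep^d(g(z_Q)+t_Q)\le C$. Let $z$ lie in $\widehat Q$ or in an adjacent box. Squaring the identity
\[
(z-z_Q)^\perp\cdot\nabla v=w_{z_Q}-w_z-(z-z_Q)''\cdot\nabla''v
\]
and integrating over $\widetilde Q$, we get
\begin{equation}\label{pair}
|z^\perp-z_Q^\perp|^2\le C\alpha\ep^2\big(g(z)+g(z_Q)+t_Q\big).
\end{equation}
Let $h_\ep$ be the step function equal to $z_Q^\perp/\sqrt\alpha$ on $Q$. By \eqref{pair}, $h_\ep$ and its difference quotients on the grid are bounded in $L^2$, uniformly in $\ep$. We also have
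\begin{equation}\label{graph}
\int_{B_3}\big|z^\perp/\sqrt\alpha-h_\ep(z'')\big|^2|u|\,d|\mu|\le C\ep^2+o(1).
\end{equation}
Indeed, on the boxes this follows from \eqref{pair}, \eqref{boxes}, and $|u||\mu|\le C\sigma$. On $B_3\cap\{|z^\perp|\ge\ep\}$, \eqref{plane} shows that $\Theta(z,\ep/2)\to0$ uniformly. Hence $\sqrt\alpha|u|\to0$ uniformly there, by \eqref{mean}, \eqref{small}, and \eqref{sup}. This set has $\sigma$-measure $O(\alpha)$ by \eqref{tilt}, so its contribution is $o(1)$.

Now let $\ep\to0$, choosing for each $\ep$ one term far enough along its sequence. The new sequence is normalized and satisfies \eqref{tilt} and \eqref{plane}. Moreover $h_\ep\to h$ in $L^2$, with $h\in H^1(T\cap B_3)$. By \eqref{graph} and \eqref{boxes}, for every affine map $\ell$ and every $B_r(x_0)\subset B_3$ centered on $T$,
\begin{equation}\label{height}
\limsup\int_{B_r(x_0)}\big|z^\perp/\sqrt\alpha-\ell(z'')\big|^2|u|\,d|\mu|\le C\int_{T\cap B_r(x_0)}|h-\ell|^2 .
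\end{equation}

\emph{Step 2: blow-up at a generic point.} By \eqref{small} and \eqref{tilt}, the measures
\[
\mu/\sqrt\alpha,\qquad v_i\cdot v_j/\alpha,\qquad v_i\cdot v_l/\sqrt\alpha,\qquad v_l\cdot v_{l'}\qquad(i,j\le d<l,l')
\]
are bounded, so we may assume that they converge weakly. At almost every $x_0\in T\cap B_2$, the $d$-dimensional blow-up of each limit is a constant multiple of $\HT$. Also, $\int_{T\cap B_r(x_0)}|h-\ell|^2=o(r^{d+2})$ for some affine $\ell$; see \cite[\S1.6 and \S6.1]{EG}. Fix such a point. The density $q_0$ of $\lim\mu/\sqrt\alpha$ at $x_0$ is not zero, because $\sigma_\infty\ge c\nu$.

Translate $x_0$ to the origin. Then apply a rigid motion of $\R^n$, within $O(\sqrt\alpha)$ of the identity, that takes the graph of $\sqrt\alpha\,\ell$ to $T$. The new tangential derivatives are $v_i+\sqrt\alpha\,\partial_i\ell\cdot\nabla^\perp v+O(\alpha|\nabla v|)$. Thus their products, divided by $\alpha$, still converge to measures whose blow-ups have the form $M_{ij}\HT$.

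Let $V_k$ be the $k$-th term of the sequence $v(r_kx)/\sqrt\alpha$, minus its mean over $\B_1$, and let $\mu_k$ be its flux. If $r_k\to0$ slowly enough, the second assertion of the lemma holds, $\mu_k\rightharpoonup q_0\HT$, and $|\mu_k|(B_R)\le C'R^d$ for $1\le R\le50/r_k$. In addition,
\begin{equation}\label{nodef}
\int_{B_R}|z^\perp|^2|V_k|\,d|\mu_k|\to0\qquad\text{for every }R.
\end{equation}
This follows from \eqref{height} and the choice of $\ell$. The subtracted mean is harmless: for a fixed radius it is bounded by \eqref{small}, so it contributes $O(\alpha)$ by \eqref{tilt}.

\emph{Step 3: strong convergence.} Differentiating \eqref{rep} and using the bounds on $\mu_k$, we see that $V_k$ is bounded in $W^{1,p}_{\rm loc}$ for $1<p<\frac{d+2}{d+1}$. Its limit has gradient $c\,q_0\int_T\nabla_x|x-z|^{-d}dz$. After adding a constant, the limit is $V=q\log|x^\perp|$, where $q$ is a negative multiple of $q_0$.

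The convergence also holds in $L^2_{\rm loc}$. Indeed, mollifying in $x''$ at scale $t$ changes $V_k$ by $O(t)$ in $L^2_{\rm loc}$, since $\nabla''V_k$ is bounded there. For fixed $t$, the two-dimensional Sobolev inequality bounds the mollified sequence in $L^{2p/(2-p)}_{\rm loc}$, and this exponent exceeds $2$.

Finally, test (A1) with $|x^\perp|^2\zeta V_k$, where $\zeta$ is a cut-off (even in $y$ if $s=1/2$). By \eqref{nodef},
\[
\int|x^\perp|^2\zeta|\nabla V_k|^2\to\frac12\int\Delta(|x^\perp|^2\zeta)|V|^2=\int|x^\perp|^2\zeta|\nabla V|^2 .
\]
Together with weak convergence, this proves the first assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{liou}]
We show that the maps $V_k$ violate (A3). Take $\eta=\eta_0(x'')\eta_1(|x^\perp|)$, with $\eta_0,\eta_1$ smooth and compactly supported, $\eta_0$ radial, and $\eta_1=1$ near $0$. Let $Y=x''\eta_0^2$, and let $X_Y$ be given by \eqref{XY1} if $s=1/2$ and by \eqref{XY2} if $s=1$. By (A2), $\delta E(x\eta^2)=\delta E(X)$ with $X=x\eta^2-X_Y$. Near $T$,
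\[
X=\phi(x'')\,x^\perp,\qquad\phi=\eta_0^2+\frac{\dv Y}{2s},\qquad\int_T\phi=\int_T\eta_0^2 ,
\]
and there the integrand of $\delta E(X)$ equals
\[
2\phi|\nabla''V_k|^2-2(\nabla\phi\cdot\nabla''V_k)\cdot(x^\perp\cdot\nabla V_k).
\]
By Lemma~\ref{second}, $\nabla''V_k\rightharpoonup0$ weakly and $x^\perp\cdot\nabla V_k\to q$ strongly in $L^2_{\rm loc}$. So a thin tube around $T$ contributes $2\tr M\int_T\phi$ in the limit.

Outside the tube, $\nabla V_k\to\nabla V$ strongly. The stress tensor of $V$ is $|q|^2|x^\perp|^{-2}({\rm Id}-2e\otimes e)$, with $e=x^\perp/|x^\perp|$. It is divergence free, and it produces no boundary term on $\{y=0\}$ because $X$ is tangent there. The boundary of the tube, whose total angle is $2\pi s$, contributes $2\pi s|q|^2\int_T\phi$.

On the other side of (A3), $|x\cdot\nabla V_k|^2\rightharpoonup(Mx''\cdot x'')\HT+|q|^2dx$. Therefore
\[
s\big(2\tr M+2\pi s|q|^2\big)\int_T\eta_0^2\le\frac{\tr M}d\int_T|x''|^2|\nabla\eta_0|^2+|q|^2\int|\nabla\eta|^2 .
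\]
Points have zero capacity in the plane, so we can choose $\eta_1$ to make the last integral arbitrarily small. Truncations of $|x''|^{-d/2}$ make the quotient $\int_T|x''|^2|\nabla\eta_0|^2/\int_T\eta_0^2$ tend to $d^2/4$. We conclude that
\[
2\pi s^2|q|^2\le\Big(\frac d4-2s\Big)\tr M\le0 ,
\]
which contradicts $q\ne0$.
\end{proof}

\section{Proof of the H\"older estimate}\label{S5}

\begin{proof}[Proof of Theorem~\ref{T1}]
If $n\le2s$, then $s\ge1/2$, and we add artificial variables to reach dimension $3$. This preserves the equation and controls the $L^1_s$ norm \cite[Section 7]{CS}. It preserves stability by Fubini's theorem in the extension. So we may assume $0<d<8s$.

Two consequences of (A1) will be used. Integrating by parts twice against a radial cut-off gives $|\mu|(B_{2r}(z))\le Cr^d\operatorname{osc}_{\B_{4r}(z)}v$. Testing next with $\zeta^2(v-v(z))$ gives
\begin{equation}\label{cacc}
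\Theta(z,r)\le C\big(\operatorname{osc}_{\B_{4r}(z)}v\big)^2 .
\end{equation}
Moreover, a locally uniform limit $v$ of admissible maps $v_k$ is admissible. Indeed, the fluxes and energies are locally bounded, so (A1) passes to the limit. Testing with $\zeta(v_k-v)$ then gives strong convergence in $H^1_{\rm loc}(y^a)$, which preserves (A2) and (A3).

Let $\alpha$ be given by Proposition~\ref{liou}, let $\rho(x)=3/4-|x|$, and set
\[
N(v)=\sup\Big\{\rho(x)^{n+2+\alpha}\frac{|v(x)-v(\tilde x)|}{|x-\tilde x|^\alpha}:\ x,\tilde x\in\B_{3/4},\ 0<|x-\tilde x|\le\rho(x)/4\Big\}.
\]
This is finite, since $|\nabla v|\le C_v(1+y^{2s-1})$ and $\alpha<s$. We claim that $N(v)\le C\|v\|_{L^1(\B_{3/4},y^a)}$. The theorem follows from the claim, because the last norm is at most $C\|u\|_{L^1_s}$ by \cite[Lemma A.1]{CS}.

If the claim fails, there are solutions with $N(v_k)=1$ and $\|v_k\|_{L^1(\B_{3/4},y^a)}\to0$. Averaging over balls of radius $t\rho(x)$, with $t$ small, shows that $\sup\rho^{n+2}|v_k|\to0$. Hence pairs $x_k,\tilde x_k$ that realize half of the supremum satisfy $r_k:=|x_k-\tilde x_k|=o(\rho(x_k))$. Rescale $v_k-v_k(x_k)$ by $r_k$ around $x_k$, and divide by $|v_k(x_k)-v_k(\tilde x_k)|$. A subsequence converges locally uniformly to a nonconstant map with finite global $C^\alpha$ seminorm.

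If $s<1$ and the distance from $x_k$ to $\{y=0\}$ is much larger than $r_k$, the limit is harmonic in $\R^{n+1}$, which is impossible. Otherwise, after a vertical translation, the limit is entire and admissible. By \eqref{cacc}, this contradicts Proposition~\ref{liou}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
We may assume $\beta\ge0$. Theorem~\ref{T1} applied to $u(R\,\cdot)$ gives $[u]_{C^\alpha(B_{R/2})}\le CR^{\beta-\alpha}$. Let $R\to\infty$.
\end{proof}

\section{Unbounded stable solutions}\label{S6}

From now on $s<1$, $n\ge3$, and $n>10s$. Thus $d>8s$, and also $d>4n/5>2$. We work in $\R^n$ and write $x=r\theta$, with $r=e^t$ and $|\theta|=1$. Constants may depend on the objects already chosen. For a map $U$ and a smooth compactly supported field $X$, define
\[
\Q_U(X)=[X\cdot\nabla U]^2-\int(X\cdot\nabla U)\cdot\big(X\cdot\nabla\Ds U\big).
\]
If $U$ is singular at the origin, $X$ is taken to vanish near it. When $U$ solves \eqref{eq}, this is the second variation in the direction $X\cdot\nabla U$. Note that $\Q_{(U,\widetilde U)}=\Q_U+\Q_{\widetilde U}$.

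In the variables $(t,\theta)$,
\begin{equation}\label{cyl}
r^{2s}\Ds U={\rm P.V.}\iint\big(U(t,\theta)-U(t+\tau,\omega)\big)e^{d\tau/2}k\,d\tau\,d\omega,
\end{equation}
where $k=c_{n,s}(2\cosh\tau-2\theta\cdot\omega)^{-\frac{n+2s}2}$. For a spherical harmonic $Y_l$ of degree $l$ and $-n<\beta<2s$, we have the classical formula $\Ds(r^\beta Y_l)=\Lambda_l(\beta)r^{\beta-2s}Y_l$, with
\begin{equation}\label{Lam}
\Lambda_l(\beta)=4^s\,\frac{\Gamma(\frac{l-\beta}2+s)}{\Gamma(\frac{l-\beta}2)}\,\frac{\Gamma(\frac{l+d+\beta}2+s)}{\Gamma(\frac{l+d+\beta}2)} .
\end{equation}
The function $\Gamma(\cdot+s)/\Gamma(\cdot)$ is increasing and strictly log-concave. Hence $H_l:=\Lambda_l(-d/2)$ increases with $l$, and $\Lambda_l$ is strictly decreasing on $[-d/2,l]$. Set $\|\psi\|^2=\int|\psi|^2r^{-2s}$, and let $\psi_l$ be the part of $\psi$ of degree $l$. The sharp Hardy inequality in each degree \cite{Y} states that
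\begin{equation}\label{hardy}
[\psi]^2\ge\sum_lH_l\|\psi_l\|^2 .
\end{equation}
We will use two simple facts. First, by \eqref{hardy}, $[g\psi]\le C[\psi]$ whenever $|g|+r|\nabla g|\le C$. Second, a quadratic form bounded below both by $c\|\psi\|^2$ and by $c[\psi]^2-C\|\psi\|^2$ is bounded below by $c'[\psi]^2$.

\subsection{A spiral that is coercive on radial fields}

\begin{lemma}\label{spiral}
Let $\Phi(\theta)=2^{-N/2}(1,\theta)^{\otimes N}$ and $\Sigma=r^{i\xi}\Phi(\theta)$, regarded as a map into a real Euclidean space. For $N$ large and then $\xi>0$ small,
\[
\Q_\Sigma(\eta x)\ge c[\eta]^2\quad\text{for all }\eta\in C_c^\infty(\R^n\setminus\{0\}),\qquad(x\cdot\nabla\Sigma)\cdot\Ds\Sigma=-c_1r^{-2s},
\]
with $c,c_1>0$.
\end{lemma}

\begin{proof}
Let $P=\Phi(\theta)\cdot\Phi(\omega)=\big(\frac{1+\theta\cdot\omega}2\big)^N\ge0$. By \eqref{cyl}, the Hermitian product $\lambda=r^{2s}\Ds\Sigma\cdot\overline\Sigma$ is constant, and
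\[
\operatorname{Re}\lambda=\iint(1-P\cos\xi\tau)e^{d\tau/2}k,\qquad\operatorname{Im}\lambda=-\iint P\sin(\xi\tau)\sinh\Big(\frac{d\tau}2\Big)k .
\]
Since $x\cdot\nabla\Sigma=i\xi\Sigma$, the second claim holds with $c_1=-\xi\operatorname{Im}\lambda$, which is positive for small $\xi$. Since $\Ds\Sigma$ is homogeneous of degree $i\xi-2s$,
\[
\xi^{-2}\Q_\Sigma(\eta x)=[\eta\Sigma]^2-\Big(\operatorname{Re}\lambda-\frac{2s}\xi\operatorname{Im}\lambda\Big)\|\eta\|^2 .
\]
Expanding the square, and writing $z=e^{t+\tau}\omega$,
\[
[\eta\Sigma]^2-\operatorname{Re}\lambda\,\|\eta\|^2=\frac{c_{n,s}}2\iint P\cos(\xi\tau)\frac{(\eta(x)-\eta(z))^2}{|x-z|^{n+2s}}\,dx\,dz .
\]
Replacing $\cos\xi\tau$ by $1$ causes an error $O(\xi^2)\|\eta\|^2$, because $\iint\tau^2e^{d\tau/2}k<\infty$. We then use the pointwise inequality
\[
(\eta(x)-\eta(z))^2\ge(1-e^{-d\tau/2})\eta(x)^2+(1-e^{d\tau/2})\eta(z)^2
\]
on $\{|\tau|>\ep\}$, and let $\ep\to0$. As $k$ is even in $\tau$, we obtain $\xi^{-2}\Q_\Sigma(\eta x)\ge(I_N-C\xi^2)\|\eta\|^2$, where
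\[
I_N=\iint P\,\Big\{\cosh\frac{d\tau}2-1-2s\,\tau\sinh\frac{d\tau}2\Big\}k\,d\tau\,d\omega .
\]
The expression in braces equals $\frac d8(d-8s)\tau^2+O(\tau^4)$ near $\tau=0$, and $d>8s$. Moreover $\int_0^1\tau^{2-n-2s}d\tau=\infty$, since $n\ge3$. Hence $\int\{\cdots\}k\,d\tau$ is a continuous function of $\theta\cdot\omega\in[-1,1)$ that tends to $+\infty$ at $1$. As $P$ concentrates at $\omega=\theta$, we have $I_N>0$ for large $N$. Choosing $\xi$ small gives $\Q_\Sigma(\eta x)\ge c\|\eta\|^2$, and the two facts above complete the proof.
\end{proof}

\subsection{A map that is coercive on tangential fields}

\begin{lemma}\label{hedge}
The inequality $\Q_h(X)\ge c[X\cdot\nabla h]^2$ holds for $h=x/|x|$. It also holds for some smooth map $h=p(t)\theta$ that equals $x/|x|$ outside $B_1$ and is a diffeomorphism of $B_1$.
\end{lemma}

\begin{proof}
We begin with an inequality for maps $\psi:\mathbb S^{n-1}\to\R^n$. Let $|\cdot|_2$ be the $L^2$ norm for the normalized measure. We claim that, uniformly in $\beta\in(0,1]$,
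\begin{equation}\label{sphere}
\sum_lH_l|\psi_l|_2^2-\Lambda_1(\beta)|\psi|_2^2+\frac{2s\Lambda_1(\beta)}\beta|\psi\cdot\theta|_2^2\ge c\Big(|\psi|_2^2+\frac1\beta|\psi\cdot\theta|^2_2\Big).
\end{equation}
By continuity we may take $\beta<1$. The maps $e_i$ and $Z_i=(n\theta_i\theta-e_i)/\sqrt{n-1}$ are orthonormal, of degrees $0$ and $2$. Let $a_i$ and $b_i$ be the corresponding coefficients of $\psi$. The rest of $\psi$ has degrees $l\ge1$, for which $H_l-\Lambda_1(\beta)\ge H_1-\Lambda_1(0)>0$. Bessel's inequality for the functions $\sqrt n\,\theta_i$ gives $|\psi\cdot\theta|_2^2\ge\frac1n\sum_i(a_i+\sqrt{n-1}\,b_i)^2$. Since $d>2$, we have $H_l\ge\Lambda_l(\beta-1)+c$ for $l=0,2$. By \eqref{Lam},
\[
\Lambda_0(\beta-1)=\Big(1-\frac{2s}{n-1+\beta}\Big)\Lambda_1(\beta),\qquad\Lambda_2(\beta-1)=\Big(1+\frac{2s}{1-\beta}\Big)\Lambda_1(\beta).
\]
So the left-hand side of \eqref{sphere} is at least
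\[
c|\psi|_2^2+2s\Lambda_1(\beta)\sum_i\Big\{-\frac{a_i^2}{n-1+\beta}+\frac{b_i^2}{1-\beta}+\frac{(a_i+\sqrt{n-1}\,b_i)^2}{n\beta}\Big\}.
\]
Each term in braces is nonnegative by the Cauchy--Schwarz inequality, because $n-1+\beta=(n-1)(1-\beta)+n\beta$. For $\beta\le1/2$ the left-hand side is also at least $c\beta^{-1}|\psi\cdot\theta|_2^2-C|\psi|_2^2$. A convex combination of the two bounds proves \eqref{sphere}. Letting $\beta\to0$, it also holds for $\beta=0$ and $\psi\cdot\theta=0$, with the quotients read as zero.

Now take a smooth $\beta_0:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$, positive on $(-\infty,0)$, and zero on $[0,\infty)$. Set $\beta(t)=\beta_0(\ep t)$ and $p(t)=\exp\int_0^t\beta$. Then $h=p(t)\theta$ is linear near the origin and has the stated form. The case $h=x/|x|$ corresponds to $\beta\equiv0$. By \eqref{cyl}, $\Ds h=r^{-2s}\lambda(t)h$, where
\[
\lambda(t)=\Lambda_1(0)+{\rm P.V.}\int\Big(1-\frac{p(t+\tau)}{p(t)}\Big)e^{d\tau/2}k_1(\tau)\,d\tau,\qquad k_1=\int\theta\cdot\omega\,k\,d\omega .
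\]
The kernel $k_1$ is even, $O(|\tau|^{-1-2s})$ near zero, and $O(e^{-(n/2+s+1)|\tau|})$ at infinity. For constant $\beta\in[0,1]$ the right-hand side equals $\Lambda_1(\beta)$, by analytic continuation from $\beta<2s$. Since $\beta'$ and $\beta''$ are $O(\ep)$, it follows that
\[
\lambda(t)=\Lambda_1(\beta(t))+O(\ep),\qquad\lambda'(t)=O(\ep),
\]
uniformly in $t$. With $\psi=X\cdot\nabla h$, a direct computation gives
\[
\Q_h(X)=[\psi]^2-\int r^{-2s}\Big\{\lambda|\psi|^2-\frac{2s\lambda-\lambda'}\beta(\psi\cdot\theta)^2\Big\}.
\]
Where $\beta=0$, we have $\psi\cdot\theta=0$ and the last term is absent. For small $\ep$, \eqref{hardy} and \eqref{sphere} on each sphere give $\Q_h(X)\ge c\|\psi\|^2$. The expression in braces is at most $C|\psi|^2$, so $\Q_h(X)\ge c[\psi]^2$.
\end{proof}

\subsection{Construction of the potential}

\begin{proof}[Proof of Theorem~\ref{T2}]
We treat both parts together. Let $D(x)=|x|$ in (a) and $D(x)=(1+|x|^2)^{1/2}$ in (b).

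\emph{Step 1: the map.} We take
\[
u=(\delta g,\ Lh,\ \Sigma_0),
\]
with $L$ large and $\delta>0$ small. In (a), $g=-\log r$, $h=x/|x|$, and $\Sigma_0=\Sigma$. Recall that $\Ds(-\log r)=Ar^{-2s}$ with $A>0$.

In (b), let $g=\gamma(-\log r)$, where $\gamma$ is smooth and concave, equals the identity on $(-\infty,0]$, and is constant on $[1,\infty)$. By concavity $\Ds g>\gamma'(-\log r)Ar^{-2s}$, so $\Ds g\ge cD^{-2s}$. Let $\Sigma_0$ be $\Sigma$ times a smooth radial cut-off that vanishes near the origin and equals $1$ outside $B_1$. If $\eta$ is supported in $\{r\ge R\}$, then $\Q_{\Sigma_0}(\eta x)-\Q_\Sigma(\eta x)=O(R^{-n})\|\eta\|^2$. Fix $R\geq2$ so large that $\Q_{\Sigma_0}(\eta x)\ge c[\eta]^2$ for such $\eta$. Let $h$ be the smooth map of Lemma~\ref{hedge}, dilated so that it is an embedding on $B_{3R}$.

In both cases each of the three maps $U=g,h,\Sigma_0$ satisfies
\[
|\nabla^{j+1}U|\le C_jD^{-j-1},\qquad|\nabla^j\Ds U|\le C_jD^{-2s-j}\qquad(j\ge0).
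\]
Hence $\Q_U$ is a bounded quadratic form for the norm $[X/D]$.

Write $X=\eta x+Y$ with $\eta=\chi\,X\cdot x/r^2$. Here $\chi=1$ in (a), while in (b) $\chi$ is smooth, vanishes in $B_R$, and equals $1$ outside $B_{2R}$. Then $Y$ is tangential wherever $\chi=1$, and in (b) $\nabla h$ is invertible on $\overline B_{2R}$. So $Y/D$ is the product of $X\cdot\nabla h$ with a matrix $G$ such that $|G|+r|\nabla G|\le C$. Lemmas~\ref{spiral} and~\ref{hedge} give
\[
\Q_h(X)\ge c[Y/D]^2,\qquad\Q_{\Sigma_0}(X)\ge c[\eta]^2-C[Y/D]^2 .
\]
Choosing first $L$ and then $\delta$, we get
\begin{equation}\label{coer}
\Q_u(X)\ge c[X/D]^2\ge c[X\cdot\nabla u]^2 .
\end{equation}
Moreover, $\mu:=\Ds u$ satisfies $|\mu|\le CD^{-2s}\le C\mu^1$.

\emph{Step 2: the potential near the image.} The map $u$ is a proper embedding, of $\R^n\setminus\{0\}$ in (a) and of $\R^n$ in (b), and $|X\cdot\nabla u|$ is comparable to $|X|/D$. In (a) its image $\mathcal M$ is invariant, with compact quotient, under a one-parameter group of isometries of $\R^m$. In (b) the image coincides, outside a compact set, with one end of that manifold. So $\mathcal M$ has a tubular neighborhood of uniform width, in which the nearest point projection has bounded derivatives.

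The map $u$ is equivariant for an orthogonal representation of $O(n)$. Therefore the one-form $\mu\cdot du$ is $O(n)$-invariant, and it equals $d\Pi$ for a radial function $\Pi$ that vanishes at infinity. For $\zeta$ in the tubular neighborhood, with nearest point $u(x)$, define
\[
F_K(\zeta)=\Pi(x)+\mu(x)\cdot(\zeta-u(x))-\frac K2D(x)^{-2s}|\zeta-u(x)|^2 .
\]
Then $\nabla F_K(u)=\mu$, so $u$ solves \eqref{eq}. In (a) the equation holds across the origin, since $u$ and $\mu$ are locally integrable and homogeneous (up to a constant).

\emph{Step 3: stability.} Let $\psi$ be a test function, vanishing near the origin in (a). Split it as $\psi^\top+\psi^\perp$, tangent and normal to $\mathcal M$, so that $\psi^\top=X\cdot\nabla u$ for a smooth compactly supported $X$. Let $\|\psi\|_*^2=\int|\psi|^2D^{-2s}\le C[\psi]^2$. By \eqref{coer}, the second variation is at least
\begin{equation}\label{sv}
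c[\psi^\top]^2+[\psi^\perp]^2+2\langle\psi^\top,\psi^\perp\rangle-C\|\psi^\top\|_*\|\psi^\perp\|_*+(K-C)\|\psi^\perp\|_*^2 ,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the bilinear form of $[\cdot]^2$ and the constants do not depend on $K$.

We estimate the double integral defining $\langle\psi^\top,\psi^\perp\rangle$. Write $\triangle\psi=\psi(x)-\psi(z)$. The tangent projections at $u(x)$ and $u(z)$ differ by at most $C|x-z|/D(z)$. Splitting both increments along the tangent and normal spaces at $u(x)$, we find
\[
|\triangle\psi^\top\cdot\triangle\psi^\perp|\le C\frac{|x-z|}{D(z)}\big(|\triangle\psi^\top||\psi^\perp(z)|+|\psi^\top(z)||\triangle\psi^\perp|\big).
\]
We use this where $|x-z|<\ep\min\{D(x),D(z)\}$. Elsewhere we use
\[
\triangle\psi^\top\cdot\triangle\psi^\perp=-\psi^\top(x)\cdot\psi^\perp(z)-\psi^\top(z)\cdot\psi^\perp(x).
\]
The Cauchy--Schwarz inequality then gives
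\[
|\langle\psi^\top,\psi^\perp\rangle|\le C\ep^{1-s}[\psi^\top][\psi^\perp]+C\ep^{-2s}\|\psi^\top\|_*\|\psi^\perp\|_* .
\]
Taking $\ep$ small and then $K$ large makes \eqref{sv} nonnegative. In (a), the inequality extends to all test functions by density and Hardy's inequality, since $|D^2F_K(u)|\le Cr^{-2s}$.

\emph{Step 4: extension to $\R^m$.} In (b), multiply $F_K$ by a cut-off equal to $1$ near $\mathcal M$. In (a), Lemma~\ref{spiral} gives $x\cdot\nabla\Pi=-(\delta^2A+c_1)r^{-2s}$. Hence $F_K$ agrees on $\mathcal M$ with $E(\zeta)=c_2e^{2s\zeta_1/\delta}$, for some $c_2>0$. In a sufficiently thin uniform neighborhood of $\mathcal M$,
\[
\partial_1F_K\ge cE,\qquad|\nabla F_K|\le CE,\qquad|F_K-E|\le CE\dist(\cdot,\mathcal M).
\]
Set $F=E+\chi(\dist(\cdot,\mathcal M))(F_K-E)$, where $\chi$ is a logarithmic cut-off with values in $[0,1]$, equal to $1$ near $0$, with small support and with $\sup t|\chi'(t)|$ small. Then $\partial_1F\ge cE$ and $|\nabla F|\le CE$ in all of $\R^m$.

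Dividing $u$ by $\delta$ and rescaling $F$ gives the stated form of $u^1$. Finally, for the solution in (b), the maps $u(\rho\,\cdot)+(\log\rho)e_1$ are smooth stable solutions of gradient systems and satisfy \eqref{cone} with the same $\kappa$. As $\rho\to\infty$ they stay bounded in $L^1_s$, while their values at the origin diverge.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. 224 (2020).

\bibitem{CS} X. Cabr\'e, T. Sanz-Perela, \emph{A universal H\"older estimate up to dimension 4 for stable solutions to half-Laplacian semilinear equations}, arXiv:2110.02245.

\bibitem{CaSi} L. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem{CSM} F. Costa, G. F. de Souza, M. Montenegro, \emph{Extremal solutions for a broad spectrum of nonlinear elliptic systems}, arXiv:2001.07235.

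\bibitem{CF} C. Cowan, M. Fazly, \emph{Regularity of the extremal solutions associated to elliptic systems}, arXiv:1206.2629.

\bibitem{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{F} M. Fazly, \emph{Regularity of extremal solutions of nonlocal elliptic systems}, arXiv:1902.04640.

\bibitem{HZZ} L.-H. Huang, Y. Zhou, W. Zou, \emph{Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities}, arXiv:2610.21641.

\bibitem{L} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999).

\bibitem{MPS} V. Millot, M. Pegon, A. Schikorra, \emph{Partial regularity for fractional harmonic maps into spheres}, arXiv:1909.11466.

\bibitem{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

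\bibitem{RO} X. Ros-Oton, \emph{Regularity for the fractional Gelfand problem up to dimension 7}, J. Math. Anal. Appl. 419 (2014).

\bibitem{RS} X. Ros-Oton, J. Serra, \emph{The extremal solution for the fractional Laplacian}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem{STV} Y. Sire, S. Terracini, S. Vita, \emph{Liouville type theorems and regularity of solutions to degenerate or singular problems part I: even solutions}, Comm. Partial Differential Equations 46 (2021).

\bibitem{SY} V. \v Sver\'ak, X. Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{X} Y. Xiao, \emph{Universal H\"older estimates for stable solutions to semilinear equations of fractional order}, arXiv:2610.24727.

\bibitem{Y} D. Yafaev, \emph{Sharp constants in the Hardy--Rellich inequalities}, J. Funct. Anal. 168 (1999).

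\end{thebibliography}

\end{document}
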